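\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Modular Symbols with One Prime Denominator]{Modular Symbols with One Prime Denominator Generate the Integral Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

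\begin{abstract}
We prove that for every sufficiently large prime $q$ the integral homology of the modular curve $X(N)$ is generated by paths between fractions with the single denominator $q$, and that modulo a fixed integer every class is represented by one such path. Consequently, for a newform of weight two and any prime $p\nmid q-1$, the number of twists of conductor $q$ whose algebraic central value is non-zero modulo $p$ tends to infinity with $q$, uniformly in $p$. There is no average over $q$ and no hypothesis on the residual representation.
\end{abstract}

\maketitle

\section{Statement of the Result}

Let $N\geq3$, let $X(N)$ be the compact modular curve attached to the principal congruence subgroup $\Gamma=\Gamma(N)$, and put $H=H_1(X(N),\bZ)$. For cusps $\xi,\xi'\in\mathbb P^1(\bQ)$ write $\{\xi,\xi'\}$ for the class of a path from $\xi$ to $\xi'$ in the homology of $X(N)$ relative to its cusps. It lies in $H$ exactly when $\xi$ and $\xi'$ are $\Gamma$-equivalent. To a positive integer $q$ we attach the set
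$$S_q=H\cap\bigl\{\{a/q,a'/q\}\;:\;a,a'\in\bZ\text{ coprime to }q\bigr\}.$$

Mazur and Rubin conjectured that the suitably normalized modular symbols of an elliptic curve at the fractions $a/q$ equidistribute modulo a prime $p$ as $q\to\infty$, see \cite[Conjecture B]{LS} and \cite[\S1.3]{HY}. This is known on average over $q$ by \cite{LS} and \cite{CN}, and the latter paper also treats some Eisenstein cases without averaging. The archimedean companion, a Gaussian law for individual $q$, was proved in \cite{KL}. Modulo a given $p$, however, it was to our knowledge open whether the symbols can be \emph{constant} in $a$ for infinitely many primes $q$. This is the question whether $S_q$ generates homology, and it is the one that governs non-vanishing of twisted $L$-values modulo $p$. We answer it.

\begin{theo}\label{main}
Let $N\geq3$ and $k,m\geq1$. For all but finitely many positive integers $q$ with at most $k$ distinct prime factors, in particular for all large primes $q$,
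\begin{enumerate}
\item[(i)] $S_q$ generates $H$, and
\item[(ii)] every class of $H/mH$ contains an element of $S_q$.
\end{enumerate}
\end{theo}

Every large integer has a large prime power divisor. So both statements hold for all large $q$ if the fractions need not be reduced.

Now let $f$ be a newform of weight two, level $N$ and trivial character. Fix a sign $\pm$ and a prime $\gp$ of $\overline\bQ$ above $p$, and put
$$[\xi]=\frac{\pi i}{\Omega^{\pm}}\Bigl(\int_{i\infty}^{\xi}f(z)\,dz\pm\int_{i\infty}^{-\xi}f(z)\,dz\Bigr).$$
We choose the period $\Omega^\pm$ so that these numbers lie in the coefficient field of $f$ (see \cite{Sh}), and so that the homomorphism $\{\xi,\xi'\}\mapsto[\xi']-[\xi]$ on $H$ is $\gp$-integral and non-zero modulo $\gp$. As $H$ maps onto $H_1(X_1(N),\bZ)$, this is the normalization by the periods of $f$ on $X_1(N)$. If $f$ has rational coefficients, then (ii) shows that for large primes $q$ the differences $[a'/q]-[a/q]$ fill all classes modulo $p$, so that at least $\sqrt p$ of the symbols are pairwise incongruent. For a primitive Dirichlet character $\chi$ with $\chi(-1)=\pm1$ let
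$$\Lalg(f,\chi)=G(\overline\chi)L(f,\chi,1)/\Omega^\pm,$$
where $G(\overline\chi)$ is the Gauss sum.

\begin{cor}\label{Lvalues}
For all $N$ and $n$ there is $q_0(N,n)$ with the following property. For every prime $q>q_0(N,n)$, every $f$ as above, either sign and every $\gp\nmid q-1$, there are at least $n$ characters $\chi$ of conductor $q$ and of the given sign for which $\Lalg(f,\chi)$ is a $\gp$-adic unit.
\end{cor}

Generation and non-vanishing were obtained by Stevens \cite{St} and Ash--Stevens \cite{AS} when the denominator may run through an infinite set, and Lee--Sun \cite{LS} count non-vanishing twists over all moduli up to a bound. For $q=r^e$ with a \emph{fixed} prime $r$, generation is the single-coordinate case of a conjecture of Sun, see \cite{KS} and \cite[\S1.4]{HY}. The closest result to ours is that of He and Yan \cite[Theorems 1.18 and 1.22]{HY}, who treat these towers. They prove $p$-adic generation for fixed $p$, and also that the symbols themselves attain every admissible residue, which for such $q$ is stronger than (ii). For prime $q$ we prove neither this stronger statement nor equidistribution. Our thresholds are ineffective.

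\section{Outline of the Proof}

For coprime $x$ and $c$ there is an ideal triangle whose sides have denominators $q$, $x$ and $c$. It expresses one symbol of denominator $q$ as a sum $D_q(x,c)$ of a symbol of denominator $c$ and a symbol of denominator $x$. The first summand depends only on $q$ modulo $c$, and the second only on $q$ modulo $Nx$. Hence $D_\sigma(x,c)$ also makes sense for a profinite ``denominator'' $\sigma$.

If the theorem fails for infinitely many $q$, these accumulate at some $\sigma$. Since homology is finitely generated, whatever is generated by the classes $D_\sigma(x,c)$ is also generated by symbols of denominator $q$ once $q$ is near $\sigma$. We need no other information about these classes. It then suffices to show that the differences $D_q(x,c)-D_\sigma(x,c)$ generate $H$.

Let $\ell$ be the first prime, in a suitable set, at which $q$ and $\sigma$ differ. It is large, and we take $x=\ell z$ with $z$ and $c$ composed of smaller primes. The symbols of denominator $c$ then cancel, and what remains is the path from a cusp $b/x$ to its translate by a fraction with denominator $\ell$. A variant of Ihara's lemma shows that such paths generate $H/mH$ if the cusp is free to move in a congruence class. Unipotent matrices move the cusp without changing the class of the path, and the large sieve shows that two such moves suffice to reach a cusp for which $z$ and $c$ exist.

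Differences between a cusp and a rational translate, together with the congruence subgroup property, are also the basis of \cite[\S2.2]{HY}. Adjusting a denominator by unipotent matrices is classical, and is usually combined with Dirichlet's theorem as in \cite{St}. What replaces the fixed prime $r$ of \cite{HY} here is the comparison with a limit point at the first prime of disagreement.

\section{Notation and Facts about Modular Symbols}

Let $\cM=H_1(X(N),\mathrm{cusps};\bZ)$, a finitely generated group containing $H$. We use the following facts from \cite[\S1]{Ma}. One has $\{\xi,\xi'\}+\{\xi',\xi''\}=\{\xi,\xi''\}$. The rule $\gamma\{\xi,\xi'\}=\{\gamma\xi,\gamma\xi'\}$ defines an action of $\SL_2(\bZ)/\Gamma=\SL_2(\bZ/N\bZ)$ on $\cM$ which preserves $H$. For $\gamma\in\Gamma$ the class $\langle\gamma\rangle=\{\xi,\gamma\xi\}$ is independent of $\xi$, and $\gamma\mapsto\langle\gamma\rangle$ is a surjective homomorphism $\Gamma\to H$. It kills unipotent elements, since these fix a cusp. Primitive vectors of $\bZ^2$ that are congruent modulo $N$ define $\Gamma$-equivalent cusps.

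Let $\cM_q\subset\cM$ be generated by all $\{a/q,a'/q\}$ with $a,a'$ coprime to $q$. An element $\sum n_a\{\infty,a/q\}$ of $\cM_q$, where $\sum n_a=0$, lies in $H$ only if the $n_a$ sum to zero over each class of cusps. Therefore
\begin{equation}\label{span}
H\cap\cM_q\text{ is generated by }S_q.
\end{equation}

We embed $\bZ$ in the compact metrizable ring
$$\cR=\bZ/N\bZ\times\prod_{r\nmid N}\bF_r,$$
where $r$ runs over primes. A pair $(x,c)$ of positive integers is \emph{admissible} for $\sigma\in\cR$ if $xc$ is squarefree and coprime to $N$, and $\sigma$ is invertible modulo $xc$. For such a pair choose integers $\alpha,b$ with
$$\alpha\equiv0\pmod N,\qquad\sigma\alpha\equiv x\pmod c,\qquad cb\equiv\sigma\pmod{Nx}$$
and define
\begin{equation}\label{defD}
D_\sigma(x,c)=\{\infty,\alpha/c\}+w_c\{\infty,b/x\},\qquad w_c=\mat{0}{-c^{-1}}{c}{0}\in\SL_2(\bZ/N\bZ).
\end{equation}
The fractions $\alpha/c$ and $b/x$ are determined modulo $N\bZ$. Thus $D_\sigma(x,c)\in\cM$ is well defined, and it depends only on $\sigma$ modulo $Nxc$.

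\begin{lemma}\label{triangle}
If $q$ is a positive integer and $(x,c)$ is admissible for $q$, then $D_q(x,c)=\{\infty,a/q\}$ for some $a$ coprime to $q$.
\end{lemma}
\begin{proof}
Take $b$ as above and put $d=(q-cb)/x$, a multiple of $N$. Since $dx\equiv q\pmod c$, the integers $c$ and $d$ are coprime. As $c$ is invertible modulo $N$, there is $\gamma=\mat{\alpha}{\beta}{c}{d}\in\SL_2(\bZ)$ with $N\mid\alpha$. Then $\gamma$ reduces to $w_c$, and $q\alpha\equiv xd\alpha\equiv x\pmod c$. The column vector $(b,x)$ is primitive, so its image under $\gamma$ is a primitive vector $(a,q)$. Finally
$$\{\infty,a/q\}=\{\infty,\gamma\infty\}+\gamma\{\infty,b/x\}=D_q(x,c).\qedhere$$
\end{proof}

Choosing $q\equiv\sigma\pmod{Nxc}$, we see that every $D_\sigma(x,c)$ has the form $\{\infty,\xi\}$. Since $X(N)$ has finitely many cusps, these elements lie in finitely many cosets of $mH$.

\section{Rational Translations}

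For $m\geq1$ let $\cT_m$ be the set of primes $\ell\equiv-1\pmod{4N}$ such that $(\ell-1)/2$ is coprime to $m$. It contains all primes $\ell\equiv-1\pmod{4Nm}$, and its elements are at least $11$. For $\ell\in\cT_m$ put
$$t=\diag(\ell,1),\qquad\Gamma'=t^{-1}\Gamma t,\qquad\Delta=\Gamma\cap\Gamma'=\Gamma\cap\Gamma_0(\ell),\qquad\Lambda=t^{-1}\Gamma(N\ell)t.$$
Then $\Gamma(N\ell^2)\subset\Lambda\subset\Delta$. The map $g\mapsto tgt^{-1}\bmod\ell$ identifies $\Gamma'/\Lambda$ with $\SL_2(\bF_\ell)$ and $\Delta/\Lambda$ with the lower triangular subgroup. For $j$ prime to $\ell$ the translation
$$u=\mat{1}{Nj/\ell}{0}{1}$$
lies in $\Gamma'$ but not in $\Delta$. It therefore normalizes $\Lambda$, and together with the maximal subgroup $\Delta$ it generates $\Gamma'$. We obtain a homomorphism
\begin{equation}\label{defpsi}
\psi:\Lambda\to H,\qquad\psi(\delta)=\langle u\delta u^{-1}\rangle-\langle\delta\rangle,
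\end{equation}
which kills unipotent elements. The next statement is a variant of Ihara's lemma \cite[\S4]{Ri}. Compare \cite[Proposition 2.5]{HY}, which is proved with adelic central extensions; the conditions defining $\cT_m$ let us avoid these.

\begin{prop}\label{ihara}
Let $\ell\in\cT_m$. The image under $\psi$ of any congruence subgroup contained in $\Lambda$ maps onto $H/mH$.
\end{prop}
\begin{proof}
We begin with two facts about homomorphisms to $\bF_p$.

(A) \emph{A homomorphism on $\Gamma(n)$ that kills all unipotent elements and a congruence subgroup is zero.} This is the Fricke--Wohlfahrt theorem \cite{Wo}: the group $\Gamma(n)/\Gamma(nn')$ is generated by the $\SL_2(\bZ)$-conjugates of $\mat1n01$. (By the Chinese remainder theorem one may work at one prime $r$. There elementary matrices generate $\SL_2(\bZ/r^e\bZ)$, and the conjugates of $\mat0100$ span $\mathfrak{sl}_2(\bF_r)$.)

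(B) \emph{If homomorphisms $\phi_1$ on $\Gamma$ and $\phi_1'$ on $\Gamma'$ agree on $\Delta$, and $\phi_1$ kills unipotent elements, then both are zero.} Indeed, the principal congruence subgroup of level $N$ in $\SL_2(\bZ[1/\ell])$ is dense in $\SL_2(\bQ_\ell)$, so it is the amalgam $\Gamma*_\Delta\Gamma'$ by \cite[II.1.4]{Trees}. The two maps therefore extend to a common homomorphism on it. Every subgroup of finite index in $\SL_2(\bZ[1/\ell])$ is a congruence subgroup \cite{Me,Se}, so $\phi_1=0$ by (A). Then $\phi_1'$ factors through the perfect group $\SL_2(\bF_\ell)$ and vanishes too.

Suppose that the proposition is false. Then there are a prime $p\mid m$ and a non-zero homomorphism $\phi:H\to\bF_p$ such that $\phi\circ\psi$ kills a congruence subgroup. We also regard $\phi$ as a homomorphism on $\Gamma$. By (A), applied to $t\Lambda t^{-1}=\Gamma(N\ell)$, we have $\phi\circ\psi=0$ on all of $\Lambda$. So $\phi|_\Lambda$ is invariant under conjugation by $u$ and by $\Delta$, hence by $\Gamma'$.

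For primes $\ell\geq5$ the group $\SL_2(\bF_\ell)$ is perfect with trivial Schur multiplier \cite[V.25]{Hu}, so $H^2(\SL_2(\bF_\ell),\bF_p)=0$. By the inflation-restriction sequence, $\phi|_\Lambda$ extends to a homomorphism $\phi'$ on $\Gamma'$. The abelianization of $\Delta/\Lambda$ is $\bF_\ell^\times$, so there is a homomorphism $\varepsilon:\bF_\ell^\times\to\bF_p$ with
\begin{equation}\label{defect}
\phi(\delta)-\phi'(\delta)=\varepsilon(d)\qquad\text{for all }\delta=\mat abcd\in\Delta.
\end{equation}
By (B) we reach a contradiction once we know that $\varepsilon=0$. For odd $p$ this is clear, because $p\nmid\ell-1$.

Let $p=2$. As $(\ell-1)/2$ is odd, it suffices to show $\varepsilon(-1)=0$. Conjugation by $\iota=\diag(-1,1)$ preserves $\Gamma$, $\Gamma'$ and the right-hand side of \eqref{defect}. Applying (B) to the differences between $\phi,\phi'$ and their conjugates, we find that both are invariant under $\iota$. Choose $a$ with $a\ell\equiv-1\pmod{N^2}$ and put $c=-(1+a\ell)/N$. Since $\ell\equiv-1\pmod N$,
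$$\gamma=\begin{pmatrix}a&N\\c&-\ell\end{pmatrix}\in\Gamma,\qquad g=-\gamma\diag(\ell,\ell^{-1})=\begin{pmatrix}-\ell a&-N/\ell\\-\ell c&1\end{pmatrix}\in\Gamma'.$$
Diagonal matrices commute with $\iota$, so $\delta=\gamma\iota\gamma^{-1}\iota=g\iota g^{-1}\iota$ lies in $\Delta$. The invariance gives $\phi(\delta)=\phi'(\delta)=0$. The lower right entry of $\delta$ is $-2a\ell-1$, and \eqref{defect} yields $\varepsilon(-1)=0$.
\end{proof}

\section{Products of Small Primes}

We first need a supply of primes that is uniform in $m$.

\begin{lemma}\label{supply}
There is $c_0=c_0(N,k)>0$ such that, for $Y$ large in terms of $N$ and $k$ and for every $m$ with at most $k$ distinct prime factors, $\cT_m$ has at least $c_0Y/\log Y$ elements below $Y$.
\end{lemma}
\begin{proof}
Among the primes $\ell\equiv-1\pmod{4N}$ we have to discard those with $\ell\equiv1\pmod p$ for some $p\mid m$, $p\nmid2N$. Fix an integer $P$. The primes $p\leq P$ leave at least $(2^{-k}/\varphi(4N)+o(1))Y/\log Y$ of them, by the prime number theorem for finitely many moduli. A prime $p>P$ removes at most $4Y/(P\log Y)$ if $p\leq\sqrt Y$, by the Brun--Titchmarsh inequality, and at most $\sqrt Y$ otherwise. Now take $P$ large in terms of $N$ and $k$.
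\end{proof}

The next lemma rests on Linnik's principle that few characters can be biased on the small primes \cite{Li}. It does not prescribe the class modulo $M$. For us it is enough that this class does not vary.

\begin{lemma}\label{cover}
Let $C\geq1$ be an integer, put $K(C)=40C(2C+1)$, and let $Y$ be large in terms of $C$. Let $1\leq M\leq Y^C$, and let $\cP$ be a set of at least $Y/(\log Y)^2$ primes up to $Y$, none dividing $M$. Then there are a class $\rho\in(\bZ/M\bZ)^\times$ and a set $\cB$ of at most $Y^{1/4}$ primes, none dividing $M$, with the following property. If $1\leq n\leq Y^C$ is coprime to $M$ and has no prime factor in $\cB\cup\cP$, then every invertible class modulo $n$ contains a product of $K(C)$ distinct primes of $\cP$ which is congruent to $\rho$ modulo $M$.
\end{lemma}
\begin{proof}
Write $K=K(C)$, $h=4C$, $\eta=1/(40C)$ and $S(\chi)=\sum_{r\in\cP}\chi(r)$. The large sieve \cite[Theorem 7.13]{IK} bounds the sum of $|\sum_{v\leq V}a_v\chi(v)|^2$ over primitive $\chi$ of conductor at most $Q$ by $(Q^2+V)\sum|a_v|^2$. We apply it to $S(\chi)^h$ with $Q=Y^{2C}$ and $V=Y^h$. Here $0\leq a_v\leq h!$ and $\sum a_v\leq Y^h$, so
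$$\sum_\chi|S(\chi)|^{2h}\leq2\,h!\,Y^{2h}.$$
Call such a $\chi$ \emph{biased} if $|S(\chi)|>Y^{1-\eta}$. There are at most $2\,h!\,Y^{1/5}\leq Y^{1/4}$ biased characters. Whenever the conductor of one of them has a prime factor not dividing $M$, we put one such factor into $\cB$. Let $\rho$ be a most frequent class modulo $M$ among the products of the $K$-element subsets of $\cP$.

Fix $n$ and an invertible class $\nu$ modulo $n$. We count the $K$-element subsets whose product is $\rho$ modulo $M$ and $\nu$ modulo $n$, using orthogonality of the characters modulo $Mn$. The characters with trivial component modulo $n$ together contribute at least
$$\frac1{Mn}\binom{|\cP|}{K}\gg_C\frac{Y^{K-2C}}{(\log Y)^{2K}}.$$
Any other character $\chi$ is induced by a primitive character that is not biased, since otherwise $\cB$ would contain a factor of $n$. No prime of $\cP$ divides $Mn$, so $|S(\chi)|\leq Y^{1-\eta}$. The sum of $\chi$ over all our products is an elementary symmetric function, equal to
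$$\frac1{K!}\sum_{\pi}\operatorname{sgn}(\pi)\prod_{\text{cycles }o\text{ of }\pi}S(\chi^{|o|}),$$
where $\pi$ runs over the permutations of $K$ letters. For $i\geq2$ we have $|S(\chi^i)|\leq Y\leq Y^{i(1-\eta)}$, so this expression has absolute value at most $Y^{K(1-\eta)}=Y^{K-2C-1}$. As orthogonality averages over the characters, the same bound holds for the total contribution of these $\chi$. Hence the count is positive.
\end{proof}

We will also use a weak form of Iwaniec's bound for Jacobsthal's function \cite{Iw}. There is an absolute constant $C_0$ such that, given at most $s$ primes and one residue class modulo each of them,
\begin{equation}\label{jacobsthal}
\text{some integer }0\leq\kappa\leq C_0s^3\text{ avoids all these classes.}
\end{equation}

\section{Proof}

We turn to Theorem~\ref{main}. The main step compares two denominators that agree at many primes.

\subsection{Small generators.}
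Write $\|\cdot\|$ for the largest absolute value of an entry of a vector or matrix.

\begin{lemma}\label{generators}
The group $\Gamma(M)$ is generated by elements $\delta$ with $\|\delta\|\leq4M^6$.
\end{lemma}
\begin{proof}
Every element of $\SL_2(\bZ/M\bZ)$ has a lift of norm at most $M^3$. To see this, lift its bottom row to $(c,d)$ with $1\leq c,d\leq M$, and add $\kappa M$ to $d$, with $0\leq\kappa<c$, to make the row primitive. Complete it to a matrix in $\SL_2(\bZ)$ of norm at most $M^2$, and correct the top row by adding less than $M$ times the bottom row. The lemma now follows from Schreier's lemma, applied to this transversal and the generators $\mat1101$, $\mat1011$ of $\SL_2(\bZ)$.
\end{proof}

\subsection{The first prime of disagreement.}
Say that a prime $r\nmid N$ \emph{separates} $\sigma,\tau\in\cR$ if their residues modulo $r$ are distinct and both non-zero.

\begin{prop}\label{compare}
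For $k,L\geq1$ there is $Y_0=Y_0(N,k,L)$ with the following property. Let $m$ have at most $k$ distinct prime factors. Let $\sigma,\tau\in\cR$ be congruent modulo $N$, each vanishing at no more than $k$ primes $r\nmid N$. Suppose that some prime of $\cT_m$ separates them, and that the least such prime $\ell$ exceeds $Y_0$. Then there are $h_0\in H$ and a set $\Sigma\subset H$ generating $H/mH$ such that each sum
$$h_0+s_1+\dots+s_i,\qquad0\leq i\leq L,\quad s_1,\dots,s_i\in\Sigma,$$
equals $D_\tau(x,c)-D_\sigma(x,c)$ for a pair $(x,c)$ admissible for both $\sigma$ and $\tau$.
\end{prop}

\begin{proof}
Throughout, $\ell$ is large in terms of $N,k,L$. In particular $\ell>N^2$.

\emph{Step 1: two sets of primes.} By Lemma~\ref{supply} and the minimality of $\ell$, there are at least $c_0\ell/\log\ell-2k$ primes $r<\ell$ in $\cT_m$ with $\sigma\equiv\tau\not\equiv0\pmod r$. Split them as evenly as possible into $\cP_1'$ and $\cP_2$. Put $C_1=30L$ and $C_2=K(C_1)$. We apply Lemma~\ref{cover} twice with $Y=\ell$. First we apply it to $\cP_2$, the modulus $N\ell$ and the exponent $C_2$, and obtain $\rho_2$ and $\cB_2$. Then we apply it to $\cP_1=\cP_1'\setminus\cB_2$, the modulus $N^2\ell$ and the exponent $C_1$, and obtain $\rho_1$ and $\cB_1$.

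Choose $j$ with $N\rho_1\rho_2j\equiv\tau-\sigma\pmod\ell$, so that $\ell\nmid j$. Let $u$ and $\psi$ be as in \eqref{defpsi}, put $w=w_{\rho_2}$, and for a cusp $\xi$ put $J(\xi)=\{\xi,u\xi\}$. For $\delta\in\Lambda$ we have
\begin{equation}\label{cocycle}
J(\delta\xi)=\{\delta\xi,\xi\}+\{\xi,u\xi\}+\{u\xi,(u\delta u^{-1})u\xi\}=J(\xi)+\psi(\delta).
\end{equation}
In particular, unipotent elements of $\Lambda$ do not change $J$.

\emph{Step 2: good vectors.} Call a primitive vector $(b,x)$ \emph{good} if $\rho_2b\equiv\sigma\pmod{N\ell}$ and $x=\ell z$, where $z\equiv\rho_1\pmod{N^2\ell}$ is a product of $C_2$ distinct primes of $\cP_1$. We claim that then
\begin{equation}\label{good}
wJ(b/x)=D_\tau(x,c)-D_\sigma(x,c)
\end{equation}
for some $c$ such that $(x,c)$ is admissible for $\sigma$ and $\tau$.

The integer $z\leq\ell^{C_2}$ is coprime to $N\ell$ and has no prime factor in $\cB_2\cup\cP_2$. Both $b$ and $\sigma$ are invertible modulo $z$. So there is a product $c$ of distinct primes of $\cP_2$ with $c\equiv\rho_2\pmod{N\ell}$ and $cb\equiv\sigma\pmod z$. The pair $(x,c)$ is admissible for $\sigma$ and $\tau$, and $w_c=w$. Checking separately modulo $Nz$ and modulo $\ell$ gives
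$$cb\equiv\sigma\pmod{Nx},\qquad c(b+Nzj)\equiv\tau\pmod{Nx}.$$
As $\sigma\equiv\tau\pmod c$, the first terms in \eqref{defD} agree for $\sigma$ and $\tau$. The second terms differ by $w\{b/x,b/x+Nj/\ell\}$, which proves \eqref{good}.

\emph{Step 3: choice of $h_0$ and $\Sigma$.} Let $1\leq z_0\leq N^2\ell$ represent $\rho_1$. By the Chinese remainder theorem choose $1\leq b_0\leq N^2\ell z_0$ with
$$\rho_2b_0\equiv\sigma\pmod{N\ell},\qquad b_0\equiv1\pmod{z_0},\qquad v_r(b_0)\leq v_r(N)\text{ for all primes }r\mid N.$$
The last condition can be met by a choice of lift modulo $N^2$. It implies that $g=\gcd(b_0,N^2)$ divides $N$, and that $b/g$ is coprime to $N$ whenever $b\equiv b_0\pmod{N^2}$.

The vector $\mathbf v_0=(b_0,\ell z_0)$ is primitive and has norm at most $\ell^4$. The vector $(b_0+Nz_0j,\ell z_0)$ is congruent to it modulo $N$, and is also primitive, because its first entry is $\tau\rho_2^{-1}$ modulo $\ell$. Therefore $h_0=wJ(b_0/\ell z_0)$ lies in $H$.

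Put $M=N^2\ell^2\leq\ell^3$. Let $\Sigma$ consist of the classes $w\psi(\delta)$, where $\delta$ runs over the generators of $\Gamma(M)\subset\Lambda$ given by Lemma~\ref{generators}. Since $w$ is an automorphism of $H$, Proposition~\ref{ihara} shows that $\Sigma$ generates $H/mH$.

\emph{Step 4: two unipotent moves.} By \eqref{cocycle}, each sum in the statement equals $wJ(b/x)$, where $(b,x)$ arises from $\mathbf v_0$ by applying at most $L$ of these generators. Thus
$$(b,x)\equiv\mathbf v_0\pmod M,\qquad\|(b,x)\|\leq(8M^6)^L\ell^4\leq\ell^{23L}.$$
By \eqref{good} it suffices to carry $(b,x)$ to a good vector by unipotent elements of $\Lambda$.

We first apply $\mat{1}{\kappa M}{0}{1}$, which replaces $b$ by $b+\kappa Mx$. A prime of $\cB_1\cup\cP_1$ that divides $x$ never divides this number. Each of the others divides it for just one class of $\kappa$. There are at most $2\ell$ primes in all, so by \eqref{jacobsthal} we can arrange that the new $b$ has no prime factor in $\cB_1\cup\cP_1$ and
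$$|b|\leq\ell^{23L}(1+8C_0\ell^6)\leq\ell^{C_1}.$$
We still have $b\equiv b_0\pmod M$. Hence $n=|b|/g$ is a positive integer coprime to $N\ell$.

The integer $x/\ell$ is coprime to $n$ and congruent to $\rho_1$ modulo $N^2\ell$. By Step 1 there is a product $z$ of $K(C_1)=C_2$ distinct primes of $\cP_1$ with $z\equiv x/\ell\pmod{N^2\ell n}$. As $g\mid N$, this modulus is a multiple of $N\ell b$. So $\ell z=x+\kappa'N\ell^2b$ for an integer $\kappa'$, and $\mat{1}{0}{\kappa'N\ell^2}{1}\in\Lambda$ carries $(b,x)$ to the good vector $(b,\ell z)$.
\end{proof}

\subsection{Passing to a limit point.}

\begin{proof}[Proof of Theorem~\ref{main}]
Increasing $k$, we may assume that $m$ has at most $k$ distinct prime factors. Suppose that (i) or (ii) fails for infinitely many $q$. Then a sequence of distinct such $q$ converges to some $\sigma\in\cR$. Like the members of the sequence, $\sigma$ vanishes at no more than $k$ primes $r\nmid N$.

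At most one member $q$ has the property that, for some $m'$, no prime of $\cT_{m'}$ separates $q$ and $\sigma$. For if $q_1$ and $q_2$ have it, with $m_1$ and $m_2$, then all but finitely many primes congruent to $-1$ modulo $4Nm_1m_2$ divide $q_1-q_2$. We discard this member if it exists.

The subgroup $\cM_\sigma$ of $\cM$ generated by all differences $D_\sigma(x,c)-D_\sigma(1,1)$ is finitely generated, and the $D_\sigma(x,c)$ lie in finitely many cosets of $mH$. Choose a finite set $F$ of pairs admissible for $\sigma$, containing $(1,1)$, which suffices to generate $\cM_\sigma$ and to represent all these cosets. Put $L=|H/mH|$. Now fix a member $q$ so close to $\sigma$ that they agree modulo $N$, at all primes $r\leq Y_0(N,k,L)$ not dividing $N$, and modulo $xc$ for each $(x,c)\in F$. Then $D_q=D_\sigma$ on $F$. Moreover, Proposition~\ref{compare} applies to $\sigma$ and $\tau=q$, both for our $m$ and with $m$ replaced by any prime $p$.

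(i) By Lemma~\ref{triangle} and the choice of $F$ we have $\cM_\sigma\subset\cM_q$. For every pair admissible for both $q$ and $\sigma$ it follows that
$$D_q(x,c)-D_\sigma(x,c)=\bigl(D_q(x,c)-D_q(1,1)\bigr)-\bigl(D_\sigma(x,c)-D_\sigma(1,1)\bigr)\in\cM_q.$$
Apply Proposition~\ref{compare} with a prime $p$ in place of $m$. Then $h_0$ and $h_0+s$ lie in $\cM_q$ for every $s\in\Sigma$, so $\Sigma\subset H\cap\cM_q$. Hence $(H\cap\cM_q)+pH=H$ for all primes $p$. As $H$ is finitely generated, $H\cap\cM_q=H$, and by \eqref{span} the set $S_q$ generates $H$.

(ii) Every element of a group of order $L$ is a sum of at most $L$ elements of any given generating set. So for $h\in H$, Proposition~\ref{compare} provides a pair with $D_q(x,c)-D_\sigma(x,c)\in h+mH$. There is $(x',c')\in F$ with
$$D_\sigma(x,c)\equiv D_\sigma(x',c')=D_q(x',c')\pmod{mH}.$$
Then $D_q(x,c)-D_q(x',c')$ lies in $h+mH$, and by Lemma~\ref{triangle} it belongs to $S_q$.

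Thus $q$ satisfies both (i) and (ii), which is a contradiction.
\end{proof}

\section{Non-vanishing of Twisted $L$-values modulo $p$}

It remains to deduce the corollary. Theorem~\ref{main} at level $N$ gives one character. To get many, we apply it at a higher level to combinations of the forms $f(\ell^iz)$.

\begin{proof}[Proof of Corollary~\ref{Lvalues}]
Fix primes $\ell_1\equiv-1\pmod{4N}$ and $\ell_2\equiv-1\pmod{4N(\ell_1-1)}$. For every prime $p$ at least one of them lies in $\cT_p$. Choose $q_0>N\ell_1\ell_2$ so that Theorem~\ref{main}(i) holds at the levels $N\ell_1^n$ and $N\ell_2^n$ for all primes $q>q_0$. Given such a $q$ and $\gp\nmid q-1$, take $\ell\in\{\ell_1,\ell_2\}\cap\cT_p$ and put $N'=N\ell^n$.

Let $\phi:H\to\overline\bF_p$ be the reduction of $\{\xi,\xi'\}\mapsto[\xi']-[\xi]$. It is non-zero by the choice of $\Omega^\pm$. The function $[\xi]$ has period one, and each class modulo $q$ contains an integer $a\equiv1\pmod N$. So $[a/q]-[1/q]$ is $\gp$-integral for all $a$ prime to $q$, and we denote its reduction by $\theta(a)$. Birch's formula \cite[I.8]{MTT} reads
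$$\Lalg(f,\chi)=\sum_{a\in(\bZ/q\bZ)^\times}\overline\chi(a)\bigl([a/q]-[1/q]\bigr)$$
for non-trivial $\chi$ modulo $q$ of the given sign. For non-trivial $\chi$ of the opposite sign the sum is zero. Since $p\nmid q-1$, Fourier inversion writes $\theta$ as a constant plus a linear combination of the reductions of those $\chi$ for which $\Lalg(f,\chi)$ is a unit.

Suppose there are fewer than $n$ of these. Let $\sum_{i<n}c_iT^i$ be the reduction of the product of $T-\chi(\ell)$ over them. Its constant coefficient is non-zero, and $\sum_ic_i\theta(\ell^ia)$ is independent of $a$. With $t=\diag(\ell,1)$ we have $t^i\Gamma(N')t^{-i}\subset\Gamma$ for $0\leq i<n$. Hence
$$\{\xi,\xi'\}\longmapsto\sum_{i<n}c_i\,\phi\bigl(\{\ell^i\xi,\ell^i\xi'\}\bigr)$$
defines a homomorphism on $H_1(X(N'),\bZ)$. It kills the set $S_q$ of level $N'$, so it is zero. In other words,
\begin{equation}\label{old}
\sum_{i<n}c_i\,\phi\bigl(\langle t^i\delta t^{-i}\rangle\bigr)=0\qquad\text{for all }\delta\in\Gamma(N').
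\end{equation}
Let $u=\mat{1}{N/\ell}{0}{1}$ and $\delta\in\Gamma(N'\ell^2)$, so that $u\delta u^{-1}\in\Gamma(N')$. Subtract \eqref{old} for $\delta$ from \eqref{old} for $u\delta u^{-1}$. The terms with $i\geq1$ cancel, because $t^iut^{-i}\in\Gamma$, and we are left with $\phi(\psi(\delta))=0$. By Proposition~\ref{ihara} this forces $\phi=0$, a contradiction.
\end{proof}

\begin{thebibliography}{MTT86}

\bibitem[AS86]{AS}
A.~Ash and G.~Stevens.
\newblock Modular forms in characteristic $\ell$ and special values of their $L$-functions.
\newblock {\em Duke Math. J.}, 53:849--868, 1986.

\bibitem[CN20]{CN}
P.~Constantinescu and A.~C. Nordentoft.
\newblock Residual equidistribution of modular symbols and cohomology classes for quotients of hyperbolic $n$-space.
\newblock arXiv:2010.12403.

\bibitem[HY26]{HY}
W.~He and X.~Yan.
\newblock Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values.
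\newblock arXiv:2612.21606.

\bibitem[Hup67]{Hu}
B.~Huppert.
\newblock {\em Endliche Gruppen I}.
\newblock Springer-Verlag, Berlin, 1967.

\bibitem[Iwa78]{Iw}
H.~Iwaniec.
\newblock On the problem of Jacobsthal.
\newblock {\em Demonstratio Math.}, 11:225--231, 1978.

\bibitem[IK04]{IK}
H.~Iwaniec and E.~Kowalski.
\newblock {\em Analytic number theory}.
\newblock American Mathematical Society, Providence, RI, 2004.

\bibitem[KS17]{KS}
M.~Kim and H.-S. Sun.
\newblock Modular symbols and modular $L$-values with cyclotomic twists.
\newblock Preprint, 2017.

\bibitem[KL26]{KL}
T.~Kim and J.~Lee.
\newblock Fixed denominator central limit theorems.
\newblock arXiv:2612.32020.

\bibitem[LS19]{LS}
J.~Lee and H.-S. Sun.
\newblock Dynamics of continued fractions and distribution of modular symbols.
\newblock arXiv:1902.06277.

\bibitem[Lin42]{Li}
Yu.~V. Linnik.
\newblock A remark on the least quadratic non-residue.
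\newblock {\em C. R. (Doklady) Acad. Sci. URSS}, 36:119--120, 1942.

\bibitem[Man72]{Ma}
Yu.~I. Manin.
\newblock Parabolic points and zeta functions of modular curves.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 36:19--66, 1972.

\bibitem[MTT86]{MTT}
B.~Mazur, J.~Tate, and J.~Teitelbaum.
\newblock On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer.
\newblock {\em Invent. Math.}, 84:1--48, 1986.

\bibitem[Men67]{Me}
J.~Mennicke.
\newblock On Ihara's modular group.
\newblock {\em Invent. Math.}, 4:202--228, 1967.

\bibitem[Rib84]{Ri}
K.~A. Ribet.
\newblock Congruence relations between modular forms.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Warsaw, 1983)}, pages 503--514. PWN, Warsaw, 1984.

\bibitem[Ser70]{Se}
J.-P. Serre.
\newblock Le probl\`eme des groupes de congruence pour $\SL_2$.
\newblock {\em Ann. of Math. (2)}, 92:489--527, 1970.

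\bibitem[Ser80]{Trees}
J.-P. Serre.
\newblock {\em Trees}.
\newblock Springer-Verlag, Berlin, 1980.

\bibitem[Shi77]{Sh}
G.~Shimura.
\newblock On the periods of modular forms.
\newblock {\em Math. Ann.}, 229:211--221, 1977.

\bibitem[Ste85]{St}
G.~Stevens.
\newblock The cuspidal group and special values of $L$-functions.
\newblock {\em Trans. Amer. Math. Soc.}, 291:519--550, 1985.

\bibitem[Woh64]{Wo}
K.~Wohlfahrt.
\newblock An extension of F.~Klein's level concept.
\newblock {\em Illinois J. Math.}, 8:529--535, 1964.

\end{thebibliography}
\end{document}
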